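# Boolean functions need n log log n noisy broadcasts, with a sharp constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** In El Gamal's noisy broadcast model, $n$ parties each hold one bit, and every broadcast is flipped independently for each listener with probability $\varepsilon$. Gallager showed that $O(n\log\log n)$ broadcasts suffice to learn the whole input. Goyal, Kindler and Saks proved a matching lower bound for that task, but left open whether any Boolean function needs a superlinear number of broadcasts. We show that an explicit quadratic polynomial over $\mathbb F_2$, and almost every Boolean function, need
$$(1+o(1))\,\frac{n\ln\ln n}{\ln((1-\varepsilon)/\varepsilon)}$$
broadcasts. A new protocol learns the whole input within the same bound, so the constant is exact for that problem too. We also prove a tight $\Omega(n\log n)$ lower bound for Boolean functions in the generalized noisy decision tree model.

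## 1. Introduction

Fix $\varepsilon\in(0,1/2)$ and put
$$\lambda=\ln\frac{1-\varepsilon}{\varepsilon}.$$
Parties $1,\dots,n$ hold bits $x_1,\dots,x_n$. A receiver, party $0$, holds no input. At each step one party, chosen by a schedule fixed in advance, broadcasts a bit that depends on its input and on what it has heard. Every other party hears this bit flipped with probability $\varepsilon$, independently over steps and listeners. At the end the receiver outputs a value.

Let $\mathrm{NB}_\varepsilon(f)$ be the least number of broadcasts needed to compute $f$ with error at most $1/3$ on every input. Our lower bounds allow shared randomness and allow the receiver to broadcast. Our protocol uses neither.

### Previous results

The model is due to El Gamal [1]. Gallager [2] proved that $O(n\log\log n)$ broadcasts suffice for the identity function, and hence for every function. Goyal, Kindler and Saks [3] proved that the identity needs $\Omega(n\log\log n)$. These results do not determine the leading constant.

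The lower bound of [3] concerns an $n$-bit output and leaves decision problems open; see also [4, §1.1]. Many natural candidates have turned out to be easy. Linear protocols exist for threshold functions [5], for several further classes [6], and for all symmetric functions, including parity [3]. To my knowledge, no superlinear lower bound with constant error was known for any Boolean function, even a non-explicit one.

Superlinear bounds are known for different problems: planar networks with limited range [4], simulation of general interactive protocols [7], and noisy queries to single bits [8]. The fixed schedule matters, since a model with adaptive scheduling admits $O(n)$ rounds for the identity [9].

### New results

For $z\in\{0,1\}^n$, let $z^i$ denote $z$ with bit $i$ flipped, and let $z^{il}$ denote $z$ with bits $i$ and $l$ flipped. For $f:\{0,1\}^n\to\{\pm1\}$, define the $n\times n$ matrix $F_z$ by
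$$F_z(i,l)=f(z^{il})\quad(i\ne l),\qquad F_z(i,i)=0.$$
Put
$$\rho(f)=\frac1n\,\mathbb E_z\|F_z\|,$$
where $z$ is uniform and $\|\cdot\|$ is the spectral norm.

Let $a_{il}$ be the mod-2 inner product of the binary expansions of $i-1$ and $l-1$. Our explicit function is
$$f^*_n(x)=(-1)^{\sum_{i<l}a_{il}x_ix_l}.$$

**Theorem 1 (lower bound).** Fix $\varepsilon\in(0,1/2)$ and $\gamma>0$, and suppose $\rho(f)\le n^{-\gamma}$. Every protocol with at most
$$\frac n\lambda\,(\ln\ln n-5\ln\ln\ln n)$$
broadcasts computes $f$ on a uniform input with probability at most $\frac12+O(1/\ln\ln n)$.

For large $n$, the hypothesis holds with $\gamma=1/8$ for $f_n^*$ and for a $1-o(1)$ fraction of all Boolean functions.

**Theorem 2 (upper bound).** There is a deterministic protocol with
$$\frac n\lambda\,(\ln\ln n+2\ln\ln\ln n)+O(n)$$
broadcasts after which, for every $x$, all parties know $x$ with probability $1-o(1)$.

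Consequently, for $f_n^*$, for almost every Boolean function, and for the identity,
$$\boxed{\ \mathrm{NB}_\varepsilon(f)=\frac{n\ln\ln n}{\ln((1-\varepsilon)/\varepsilon)}+O(n\ln\ln\ln n).\ }$$

A *generalized noisy decision tree* [3] has access to arbitrarily many independent $\varepsilon$-noisy copies of $x$. Each query evaluates an arbitrary Boolean function of one copy. Queries are adaptive, and copies may be reused. Goyal, Kindler and Saks proved an $\Omega(n\log n)$ depth bound for the identity. We obtain it for Boolean functions.

**Theorem 3.** Fix $\varepsilon\in(0,1/2)$ and $\gamma>0$. If $\rho(f)\le n^{-\gamma}$, the least depth of a generalized noisy decision tree computing $f$ with error $1/3$ is $\Theta(n\log n)$.

### Method and credit

Our change-of-measure step parallels the converse method of Xu and Raginsky [10]. There one conditions on part of the input and uses a data-processing inequality to bound the information that passes through the noisy channels. One then changes measure to a reference law under which success is limited by a small-ball probability. For a Boolean function that probability is at least $1/2$, so a direct application certifies at most one bit of information.

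We study the *locations* $(i,l)$ of two flips planted in a known random string $z$. The reference law is the run on $z$. We show that the likelihood ratio of the transcript is approximately
$$\exp\big(\Lambda_i+\Lambda_l-\langle u_i,u_l\rangle\big),$$
where a data-processing inequality controls $\Lambda_i$ and $\|u_i\|^2$. Such a matrix cannot correlate with a matrix of small spectral norm. Thus $\rho(f)$ plays a role like that of the small-ball probability, and our argument certifies $\Omega(\log n)$ information even though the output is one bit.

We use several known ideas, and prove the forms we need:

- the blackboard simulation of [3];
- data processing under bounded likelihood ratios, as in [11];
- the pinning lemma [12, 13];
- the entropic proof of the level-one inequality [14];
- the factorization-norm view of discrepancy [15].

## 2. The main inequality

A *noisy-copy protocol* is defined as follows. Each coordinate $i$ has a channel $W_i$ from $\{0,1\}$ to a finite alphabet, with positive transition probabilities and
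$$R^{-1}\le W_i(y\mid1)/W_i(y\mid0)\le R.$$
There are finitely many players. Player $j$ receives a copy $Y^j\sim\bigotimes_iW_i(\cdot\mid x_i)$, independently of the other players.

The players write $B$ bits $\tau=(\tau_1,\dots,\tau_B)$ on a noiseless blackboard. The speaker at step $s$ is determined by $\tau_{<s}$. The bit $\tau_s$ is determined by $\tau_{<s}$ and the speaker's copy. The output is a function $\mathrm{out}(\tau)\in\{\pm1\}$.

**Theorem 4.** There are absolute constants $C,n_0$ with the following property. Let $B\ge n\ge n_0$, put
$$\kappa=R(2+\ln R)^2\,B/n,$$
and suppose $\kappa\le K\le\ln n$. Then, for every $f$ and uniform $x$,
$$\big|\mathbb E[f(x)\,\mathrm{out}(\tau)]\big|\le \frac{C\kappa}{K}+e^{10K}\big(2\rho(f)+n^{-1/5}\big).$$

By averaging, this also holds for protocols that use randomness independent of $x$ and the copies.

Sections 3 and 4 prove Theorem 4. There we have $R\le\ln n$, $B\le n\ln n$ and $K\ge\kappa\ge4$. We write $X\lesssim X'$ if $X\le C'(\ln n)^{C'}X'$ for an absolute constant $C'$. In particular, $\lesssim$ absorbs fixed powers of $R$ and of $B/n$. Relative entropy $D$ is measured in nats.

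## 3. Local structure of the transcript

### 3.1 Side information and notation

Let $h=\lfloor n/2\rfloor$. Independently of the copies, choose:

- $r$ uniformly from $\{0,\dots,h-1\}$;
- a uniform set $S\subset[n]$ of size $r$;
- a uniform ordered pair $(i,l)$ of distinct elements outside $S$.

For the analysis, we reveal the coordinates in $S$ of every copy. Put
$$Z=\big(S,(Y^j_S)_j\big),\qquad \omega=(Z,\tau).$$
Let $\mathbb P_z$ be the law of this experiment on input $z$. Given $\omega$, the pair $(i,l)$ is still uniform outside $S$.

Let $A_j$ be the set of values of $Y^j$ consistent with the bits that $j$ wrote in $\tau$. The transcript equals $\tau$ exactly when $Y^j\in A_j$ for every $j$, and the same holds for prefixes. Thus, on a fixed input, the copies remain independent given $Z$ and any prefix of $\tau$.

Put $M=\lceil\sqrt n\rceil$. Let $\bar A_j\supseteq A_j$ be the set of values consistent with the first $M$ bits written by $j$, or with all of them if there are fewer. For fixed $\omega$, define the positive numbers
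$$g_j(z)=\mathbb P_z(Y^j\in A_j\mid Y^j_S),\qquad \bar g_j(z)=\mathbb P_z(Y^j\in\bar A_j\mid Y^j_S).$$
If $z'$ agrees with $z$ on $S$, then
$$\frac{\mathbb P_{z'}(\omega)}{\mathbb P_z(\omega)}=\prod_j\frac{g_j(z')}{g_j(z)}.\tag{1}$$
For distinct $i,l\notin S$, define
$$\Lambda_i(z)=\sum_j\ln\frac{g_j(z^i)}{g_j(z)},\qquad
\Lambda_{il}(z)=\sum_j\ln\frac{g_j(z^{il})}{g_j(z)},\qquad
u_i(z)=\Big(\ln\frac{\bar g_j(z^i)}{\bar g_j(z)}\Big)_j.$$
The number $\Lambda_i(z)$ and the Euclidean vector $u_i(z)$ depend on $(z,\omega,i)$, but not on $l$.

**Proposition 5.** For every $z$, with expectations under $\mathbb P_z$:

(a) $\mathbb E|\Lambda_i(z)|\le2\kappa$.

(b) $\mathbb E\|u_i(z)\|^2\le2\kappa$.

(c) $\mathbb E\|u_i(z^l)-u_i(z)\|\le n^{-1/5}$.

(d) $\mathbb E\big|\Lambda_{il}(z)-\Lambda_i(z)-\Lambda_l(z)+\langle u_i(z),u_l(z)\rangle\big|\le n^{-1/5}$.

### 3.2 Two lemmas

Subscripts on a distribution denote marginals.

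**Lemma 6 (pinning).** Let $P$ be a product distribution on $n$ coordinates, let $A$ be an event of positive probability, and put $k=\ln(1/P(A))$. Then
$$\sum_iD\big(P(\cdot\mid A)_i\,\|\,P_i\big)\le k.\tag{2}$$
Moreover, let $Y\sim P(\cdot\mid A)$ be independent of $(S,i,l)$, and let $Q$ be its conditional law given $Y_S$. Then
$$\mathbb E\,D(Q_i\|P_i)\le\frac{2k}n,\qquad
\mathbb E\,D(Q_{il}\|Q_i\otimes Q_l)\le\frac{6k}{n^2}.$$

*Proof.* We have $D(P(\cdot\mid A)\|P)=k$. Relative entropy with respect to a product measure is superadditive, which gives (2).

For $0\le r\le n-1$, let $\psi(r)$ be the mean of $D(Q_i\|P_i)$ when $S$ is uniform of size $r$ and $i$ is uniform outside $S$. The chain rule in a uniformly random order gives $\sum_r\psi(r)=k$. Revealing one more coordinate $l$ gives
$$\psi(r+1)-\psi(r)=\mathbb E\big[D(Q_{il}\|Q_i\otimes Q_l)\ \big|\ |S|=r\big]\ge0.$$
Hence $\psi(r)\le\psi(h)\le k/(n-h)\le2k/n$ for $r\le h$. Averaging the last display over $r<h$ gives at most $\psi(h)/h\le6k/n^2$. ∎

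**Lemma 7 (data processing).** Let $P,Q$ be distributions on a finite set. Let $R^{-1}\le\varphi\le R$ satisfy $\mathbb E_P\varphi=1$. Put $w=\mathbb E_Q\varphi$ and $L=2+\ln R$. Then
$$(\ln w)^2\le RL^2D(Q\|P),\qquad w-1-\ln w\le\tfrac12RL^2D(Q\|P).$$

*Proof.* Put $y=\sqrt w$. By the triangle inequality and the bound $\|\sqrt Q-\sqrt P\|_2^2\le D(Q\|P)$,
$$|y-1|=\big|\,\|\sqrt{Q\varphi}\|_2-\|\sqrt{P\varphi}\|_2\big|\le\sqrt{R\,D(Q\|P)}.$$

We claim that $|\ln w|\le L|y-1|$. For $w\ge1$, this follows from $\ln y\le y-1$. For $w=e^{-s}$ with $0\le s\le\ln R$, it follows from $1-e^{-s/2}\ge s/(2+s)$. This proves the first inequality.

For the second, write
$$w-1-\ln w=(y-1)^2+2(y-1-\ln y).$$
The last term is at most $(y-1)^2$ if $y\ge1$, and at most $(\ln y)^2\le L^2(y-1)^2/4$ if $y<1$. Since $L\ge2$, the total is at most $L^2(y-1)^2/2$. ∎

### 3.3 Proof of Proposition 5

Fix $z$ and omit it from the notation where possible. Let $P=\bigotimes_iW_i(\cdot\mid z_i)$. Let $Q^j$ be $P$ conditioned on $A_j$ and on the revealed value of $Y^j_S$. Define $\bar Q^j$ in the same way using $\bar A_j$.

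**Entropy bounds.** Given $\tau$, the copy $Y^j$ has law $P(\cdot\mid A_j)$. Also,
$$\mathbb E\sum_j\ln\frac1{P(A_j)}=\mathbb E\ln\frac1{\mathbb P_z(\tau)}\le B.$$
Applying Lemma 6 conditionally on $\tau$ gives
$$\mathbb E\sum_jD(Q^j_i\|P_i)\le\frac{2B}n,\qquad
\mathbb E\sum_jD(Q^j_{il}\|Q^j_i\otimes Q^j_l)\le\frac{6B}{n^2}.\tag{3}$$

Both bounds also hold for $\bar Q^j$. To bound the $j$th term, condition on the transcript up to the $M$th bit written by $j$, or on the whole transcript if there is no such bit. Then $Y^j$ has law $P(\cdot\mid\bar A_j)$, and $P(\bar A_j)\ge P(A_j)$.

Let $\varphi_i(y)=W_i(y_i\mid1-z_i)/W_i(y_i\mid z_i)$. Then
$$\frac{g_j(z^i)}{g_j(z)}=\mathbb E_{Q^j}\varphi_i,\qquad
\frac{g_j(z^{il})}{g_j(z)}=\mathbb E_{Q^j}[\varphi_i\varphi_l],\tag{4}$$
and the same identities hold with bars.

**Parts (a) and (b).** Part (b) follows from Lemma 7 and the barred versions of (3) and (4).

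For (a), put $w_j=\mathbb E_{Q^j}\varphi_i$. This is a conditional expectation of $\varphi_i(Y^j)$, so $\mathbb Ew_j=1$. By Lemma 7 and (3),
$$\mathbb E[-\Lambda_i]=\mathbb E\sum_j(w_j-1-\ln w_j)\le\kappa.$$
By (1), $\mathbb E\max(\Lambda_i,0)\le\mathbb Ee^{\Lambda_i}=1$. Hence $\mathbb E|\Lambda_i|\le\kappa+2\le2\kappa$.

**Part (c).** Define
$$m_j=\ln\mathbb E_{Q^j}[\varphi_i\varphi_l]-\ln\big(\mathbb E_{Q^j}\varphi_i\;\mathbb E_{Q^j}\varphi_l\big),$$
and define $\bar m_j$ using $\bar Q^j$. Both arguments of the logarithms are at least $R^{-2}$. They differ by at most $R^2$ times the total variation distance between $Q^j_{il}$ and $Q^j_i\otimes Q^j_l$. Pinsker's inequality and (3) therefore give
$$\mathbb E\|m\|^2\lesssim\frac1n,\qquad \mathbb E\|\bar m\|^2\lesssim\frac1n.\tag{5}$$
Since $u_i(z^l)-u_i(z)=\bar m$, part (c) follows for large $n$.

**Part (d).** We have $\Lambda_{il}-\Lambda_i-\Lambda_l=\sum_jm_j$. Let $p_j$ and $q_j$ be the $j$th coordinates of $u_i$ and $u_l$. We must show that $\sum_j(m_j+p_jq_j)$ is small.

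*Step 1: few players write many bits.* We have $m_j=\bar m_j$ unless $j$ writes more than $M$ bits. There are at most $B/M$ such players. By Cauchy–Schwarz and (5),
$$\mathbb E\Big|\sum_j(m_j-\bar m_j)\Big|\le\sqrt{B/M}\;\mathbb E\big(\|m\|+\|\bar m\|\big)\lesssim n^{-1/4}.\tag{6}$$

*Step 2: the remaining terms are small in square sum.* Put $V=\sum_j(p_j^2q_j^2+\bar m_j^2)$. We claim that
$$\mathbb EV\lesssim n^{-1/2}.\tag{7}$$
Lemma 7, together with (2) on the coordinates outside $S$, gives
$$\sum_{i\notin S}(u_i)_j^2\lesssim\ln(1/\bar g_j(z)).$$
Given $\omega$, the pair $(i,l)$ is uniform outside $S$. Therefore
$$\mathbb E[p_j^2q_j^2\mid\omega]\lesssim n^{-2}\ln^2\bar g_j(z).$$

Let $\pi_s=\mathbb P_z(\tau_s\mid Z,\tau_{<s})$. By conditional independence of the copies, $\bar g_j(z)$ is the product of $\pi_s$ over the first at most $M$ turns of player $j$. Cauchy–Schwarz gives
$$\sum_j\ln^2\bar g_j(z)\le M\sum_{s=1}^B\ln^2\pi_s.$$
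Each $\tau_s$ is binary and $a\ln^2a\le1$ on $(0,1]$, so $\mathbb E\ln^2\pi_s\le2$. Thus $\mathbb E\sum_jp_j^2q_j^2\lesssim MB/n^2$. Together with (5), this proves (7).

*Step 3: cancellation between players.* Put
$$b_j=\mathbb E_{\bar Q^j}\big[(\varphi_i-1)(\varphi_l-1)\big].$$
Condition on $(Z,i,l)$ and consider the martingale
$$X_j(s)=\mathbb E\big[(\varphi_i(Y^j)-1)(\varphi_l(Y^j)-1)\ \big|\ Z,i,l,\tau_{\le s}\big].$$
It starts at $0$, because the two factors are independent and centered. It changes only when $j$ speaks. Hence
$$b_j=\sum_s\mathbf 1\{s\text{ is one of the first }M\text{ turns of }j\}\,\big(X_j(s)-X_j(s-1)\big).$$
Each indicator is determined by $\tau_{<s}$, and for each $s$ it is nonzero for at most one player. Martingale increments at different times are orthogonal, so $\mathbb E[b_jb_{j'}]=0$ for $j\ne j'$. Therefore
$$\mathbb E\Big(\sum_jb_j\Big)^2=\mathbb E\sum_jb_j^2.\tag{8}$$

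*Step 4: linearization.* By (4),
$$b_j=(e^{p_j}-1)(e^{q_j}-1)+e^{p_j+q_j}(e^{\bar m_j}-1).$$
With $\chi(a)=\int_0^1e^{as}\,ds$, this reads
$$b_j=p_jq_j\,\chi(p_j)\chi(q_j)+\bar m_j\,e^{p_j+q_j}\chi(\bar m_j).$$
Here $|p_j|,|q_j|\le\ln R$ and $|\bar m_j|\le4\ln R$. The two multipliers equal $1$ at the origin. On this range, they and their first derivatives are bounded by a constant times a fixed power of $R$. Consequently,
$$|b_j|\lesssim|p_jq_j|+|\bar m_j|,$$
$$|b_j-p_jq_j-\bar m_j|\lesssim\big(|p_jq_j|+|\bar m_j|\big)\big(|p_j|+|q_j|+|\bar m_j|\big).$$

The first estimate, with (7) and (8), gives $\mathbb E|\sum_jb_j|\lesssim n^{-1/4}$. The second, with Cauchy–Schwarz, part (b), (5) and (7), gives
$$\mathbb E\sum_j|b_j-p_jq_j-\bar m_j|\lesssim\mathbb E\Big[\sqrt V\,\big(\|u_i\|+\|u_l\|+\|\bar m\|\big)\Big]\lesssim n^{-1/4}.$$
Combining these with (6) yields $\mathbb E|\sum_j(m_j+p_jq_j)|\lesssim n^{-1/4}$. This proves (d) for large $n$. ∎

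## 4. Proof of Theorem 4

Choose $z$ uniformly and independently of $(S,i,l)$, and run the protocol on $x=z^{il}$. Then $x$ is also uniform and independent of $(S,i,l)$.

Call an index $i\notin S$ *good* for $(z,\omega)$ if
$$\Lambda_i(z)\le3K\quad\text{and}\quad\|u_i(z)\|^2\le4K.$$
Let $G_i$ be the indicator of this event. It depends only on $(z,\omega,i)$.

**The planted indices are usually good.** Apply Proposition 5 at the true input $x$, for both orders of $i$ and $l$. By Markov's inequality, outside an event of probability $O(\kappa/K+n^{-1/5})=O(\kappa/K)$, we have
$$|\Lambda_i(x)|,\ |\Lambda_l(x)|,\ \|u_i(x)\|^2,\ \|u_l(x)\|^2\le K,$$
and the errors in (c) and (d) are at most $1$.

Since $z=x^{il}$ and $z^i=x^l$, these bounds imply
$$\|u_i(z)\|=\|u_i(x^l)\|\le\sqrt K+1\le2\sqrt K,$$
$$\Lambda_i(z)=\Lambda_l(x)-\Lambda_{il}(x)\le2K+1\le3K,$$
$$\Lambda_{il}(z)=-\Lambda_{il}(x)\le3K+1.$$
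The same bounds hold with $i$ and $l$ exchanged. Thus
$$\Pr\big[G_iG_l=0\ \text{ or }\ \Lambda_{il}(z)>10K\big]=O(\kappa/K).\tag{9}$$

**Change of measure.** From now on, every $\Lambda$ and $u$ is evaluated at $z$. Let $\mathbb E^0$ denote expectation when the protocol is run on $z$ instead of $x$. By (1),
$$\mathbb E[f(x)\,\mathrm{out}]=\mathbb E^0\big[F_z(i,l)\,\mathrm{out}\cdot e^{\Lambda_{il}}\big].$$
By (1) and (9), replacing $e^{\Lambda_{il}}$ with $G_iG_l\min(e^{\Lambda_{il}},e^{10K})$ changes this expectation by $O(\kappa/K)$.

Put $\widetilde\Lambda_{il}=\Lambda_i+\Lambda_l-\langle u_i,u_l\rangle$. If both indices are good, then $\widetilde\Lambda_{il}\le10K$. The function $a\mapsto\min(e^a,e^{10K})$ is $e^{10K}$-Lipschitz. So Proposition 5(d), now applied at $z$, gives
$$\big|\mathbb E[f(x)\,\mathrm{out}]\big|\le
\Big|\mathbb E^0\big[F_z(i,l)\,\mathrm{out}\cdot G_iG_le^{\widetilde\Lambda_{il}}\big]\Big|+O(\kappa/K)+e^{10K}n^{-1/5}.\tag{10}$$

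**Factorization.** Fix $(z,\omega)$, which also fixes the output. For indices outside $S$, define Hilbert space vectors
$$\alpha_i=G_ie^{\Lambda_i}\bigoplus_{d\ge0}\frac{u_i^{\otimes d}}{\sqrt{d!}},\qquad
\beta_l=G_le^{\Lambda_l}\bigoplus_{d\ge0}\frac{(-u_l)^{\otimes d}}{\sqrt{d!}}.$$
Then $\langle\alpha_i,\beta_l\rangle=G_iG_le^{\widetilde\Lambda_{il}}$, and
$$\|\alpha_i\|^2=\|\beta_i\|^2=G_ie^{2\Lambda_i+\|u_i\|^2}\le e^{10K}.$$
Let $n'=n-|S|$. Since $F_z$ has zero diagonal,
$$\Big|\sum_{\substack{i,l\notin S\\ i\ne l}}F_z(i,l)\langle\alpha_i,\beta_l\rangle\Big|
\le\|F_z\|\Big(\sum_i\|\alpha_i\|^2\Big)^{1/2}\Big(\sum_l\|\beta_l\|^2\Big)^{1/2}
\le\|F_z\|\,n'e^{10K}.$$
Under $\mathbb E^0$, given $(z,\omega)$, the pair $(i,l)$ is uniform among $n'(n'-1)$ pairs, and $n'-1\ge n/2$. The first term on the right of (10) is therefore at most $2e^{10K}\rho(f)$. ∎

## 5. Proofs of Theorems 1 and 3

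### Hard functions

For $f=f_n^*$ and $i\ne l$,
$$f(z^{il})=f(z)f(z^i)f(z^l)(-1)^{a_{il}}.$$
The matrix $((-1)^{a_{il}})$ is a principal submatrix of a Sylvester–Hadamard matrix of order less than $2n$. Its norm is thus at most $\sqrt{2n}$. Removing the diagonal changes the norm by at most $1$, and changing signs of rows and columns preserves it. Hence
$$\rho(f_n^*)\le(\sqrt{2n}+1)/n.$$

For a uniformly random $f$ and fixed $z$, the entries of $F_z$ above the diagonal are independent signs. Counting closed walks of length four gives $\mathbb E_f\operatorname{tr}F_z^4\le2n^3$. So $\mathbb E_f\rho(f)\le(2/n)^{1/4}$. By Markov's inequality, $\rho(f)\le n^{-1/8}$ with probability $1-O(n^{-1/8})$.

### From broadcasts to noisy copies

The following simulation is essentially that of [3].

**Lemma 8.** Suppose a protocol uses $T$ broadcasts, of which party $i$ makes $t_i$. Then a randomized noisy-copy protocol with $B=2T+1$ has the same output distribution on every input. Its channel $W_i$ consists of $t_i$ independent $\varepsilon$-noisy samples of $x_i$.

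*Proof.* For $0\le j\le n$, player $j$ maintains the list of bits heard by party $j$. When party $v$ is scheduled to broadcast, player $v$ writes two bits $c_0,c_1$. These are the bits party $v$ would send, given its list, if $x_v=0$ and if $x_v=1$. For the receiver they are equal.

If $c_0=c_1$, every other player records $c_0$, flipped with probability $\varepsilon$ using fresh randomness. Otherwise the true broadcast is $c_0\oplus x_v$. Every other player then records $c_0\oplus y$, where $y$ is its next unused noisy sample of $x_v$.

In both cases the recorded bits are independent $\varepsilon$-noisy versions of the true broadcast, with noise independent of the past. Finally, player $0$ writes the output. ∎

### Proof of Theorem 1

By padding, assume $t:=T/n\ge1$. Let $U=\{i\in[n]:t_i\le t+1\}$. By Markov's inequality, $|U|\ge n/(t+1)$.

Apply Lemma 8, and fix the input bits outside $U$. The samples of those bits become randomness independent of $x_U$ and of its samples. We obtain a noisy-copy protocol on $|U|$ coordinates with
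$$R=e^{\lambda(t+1)},\qquad 1\le B/|U|\le3t(t+1).$$
Since $\lambda t\le\ln\ln n-5\ln\ln\ln n$,
$$\kappa=O(e^{\lambda t}t^4)=O\Big(\frac{\ln n}{\ln\ln n}\Big).$$

The matrices associated with a restriction of $f$ are principal submatrices of the matrices $F_z$. So the average of $\rho$ over the restrictions is at most $(t+1)\rho(f)$.

Apply Theorem 4 with $K=\frac1{20}\min(\gamma,\frac15)\ln n$. For large $n$ we have $\kappa\le K\le\ln|U|$. Averaging over the restrictions gives
$$|\mathbb E[f(x)\,\mathrm{out}]|\le O(1/\ln\ln n)+n^{-\Omega(1)}.$$
The success probability is $\frac12+\frac12\mathbb E[f(x)\,\mathrm{out}]$. ∎

### Proof of Theorem 3

A generalized noisy decision tree of depth $B$ is a noisy-copy protocol with $R=e^\lambda$. Pad it so that $B\ge n$, and take $K$ as above. If $B\le c\,n\ln n$ for a sufficiently small $c=c(\varepsilon,\gamma)>0$, Theorem 4 bounds the correlation with $f$ by $1/4$ for large $n$. Error at most $1/3$ requires correlation at least $1/3$.

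For the upper bound, query each bit in $O(\log n)$ different copies and take majorities. ∎

## 6. Proof of Theorem 2

Each party first repeats its bit $t$ times, and all later phases together cost $O(n)$ broadcasts. Majority decoding of the repetitions has error exponent $-\frac12\ln(4\varepsilon(1-\varepsilon))$, which is less than $\lambda/2$. To reach the exponent $\lambda$, we use the rare listeners whose $t$ receptions *all* contradict a tentative estimate.

Using only extreme observations is reminiscent of Hellman and Cover [16]. Phase 2 below is Gallager's group coding [2] on much smaller groups. The reassignment of helpers in Phase 4 follows an idea from [17].

We use two standard coding facts.

- For large $s$ there is a code $\{0,1\}^s\to\{0,1\}^{4s}$ of minimum distance greater than $4s/5$, by the Gilbert–Varshamov bound.
- A party can *send* a $k$-bit message using $O_\varepsilon(k)$ broadcasts so that each listener decodes it incorrectly with probability at most $e^{-k}$. This follows from the first fact by repeating each code symbol a constant number of times.

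Let $n$ be large, and set
$$t=\Big\lceil\frac{\ln\ln n+2\ln\ln\ln n}{\lambda}\Big\rceil,\qquad
R=e^{\lambda t},\qquad b=\lfloor\varepsilon^{-t}/4\rfloor,\qquad r=\lfloor b/t\rfloor.$$
Then
$$R/t=\omega(\ln n),\qquad b=(\ln n)^{O(1)},\qquad r\ge\varepsilon^{-t}/(8t).$$

Party 1 is the *leader*. Partition $[n]$ into *groups* with sizes in $[t^2,2t^2]$. Separately, partition $[n]$ into *blocks* with sizes in $[b,2b]$. For each block, fix $r$ distinct *watchers*. These are parties other than the leader that lie in no group meeting the block.

**Phase 1: repetition.** Each party broadcasts its input $t$ times.

**Phase 2: a tentative estimate.** In a group of size $s$, each member estimates all $s$ input bits of the group by majority, and encodes its estimate with the code above. Each member is responsible for four code positions. It broadcasts each of these four symbols a sufficiently large constant number of times. The leader takes majorities and decodes to the nearest codeword. This costs $O(n)$ broadcasts and gives the leader an estimate $\hat x$.

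Call a member *bad* if its estimate is wrong or the leader misreads one of its four symbols. Its estimate is wrong with probability at most $2t^2e^{-\Omega(t)}=o(1)$. So the members are bad independently, each with probability at most $1/20$.

Decoding succeeds if at most $s/10$ members are bad. By Hoeffding's inequality,
$$\Pr[\hat x_i\ne x_i]\le e^{-t^2/200}.$$
Call a block *dirty* if $\hat x$ is wrong somewhere in it. The expected number of coordinates in dirty blocks is at most $2bn\,e^{-t^2/200}=o(n/\ln^2n)$. Hence, with probability $1-o(1)$,
$$\text{at most }n/\ln^2n\text{ coordinates lie in dirty blocks.}\tag{11}$$

**Phase 3: finding the dirty blocks.** The leader sends $\hat x$. All parties decode it correctly with probability at least $1-ne^{-n}$.

A watcher calls a coordinate $i$ of its block *suspicious* if all $t$ of its Phase 1 receptions of $x_i$ differ from $\hat x_i$. It sends the position within the block of the least suspicious coordinate, or "none". Since $2b+1\le\varepsilon^{-t}$, this report fits in $\lceil t\log_2(1/\varepsilon)\rceil$ bits. The leader misreads it with probability at most $\varepsilon^t$. All reports together cost $(n/b)\,r\cdot O(t)=O(n)$ broadcasts.

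The leader *flags* a block if one position appears in at least $R/(64t)$ of its decoded reports.

Condition on $\hat x$ and on its correct delivery. The watchers' Phase 1 receptions from their block were not used in Phase 2. They therefore still have their original independent distributions.

- **A dirty block.** Let $i$ be its least wrong coordinate. A watcher finds $i$ suspicious with probability $(1-\varepsilon)^t$. Independently, it finds no earlier coordinate suspicious with probability at least $1-2b\varepsilon^t\ge1/2$. Its report is read correctly with probability at least $1/2$. The expected number of decoded reports naming $i$ is thus at least
$$r(1-\varepsilon)^t/4\ge R/(32t).$$
By the Chernoff bound, the block goes unflagged with probability at most $e^{-R/(256t)}=n^{-\omega(1)}$.

- **A block that is not dirty.** Each decoded report names a given position with probability at most $2\varepsilon^t$, independently over watchers. The expected count is at most $2r\varepsilon^t\le1$. The count therefore reaches $a=\lceil R/(64t)\rceil$ with probability at most $1/a!=n^{-\omega(1)}$.

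By a union bound, the flagged blocks are exactly the dirty blocks with probability $1-o(1)$.

**Phase 4: repair.** The leader sends the set of coordinates in flagged blocks, as an $n$-bit message. Every party then broadcasts its input once more.

When (11) holds and the flags are correct, a fixed rule assigns disjoint sets of $\lfloor\ln^2n\rfloor$ parties to the flagged coordinates. Each party broadcasts the value it just heard for its assigned coordinate, using its own input if that coordinate is its own. A party without an assignment broadcasts $0$. The schedule therefore does not depend on the assignment.

For each flagged coordinate, the leader obtains $\lfloor\ln^2n\rfloor$ independent values. Each is wrong with probability at most $2\varepsilon(1-\varepsilon)<1/2$. Majority voting recovers all flagged coordinates, except with probability $ne^{-\Omega(\ln^2n)}=o(1)$. The leader now knows $x$ and sends it to everyone.

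The protocol is deterministic, has a fixed schedule, uses $tn+O(n)$ broadcasts, and fails with probability $o(1)$ on every input. ∎
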